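\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title[Topological Rigidity for Hamiltonian Circle Actions]{Topological Rigidity for Hamiltonian Circle Actions on Cohomology Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D20, 57R67, 57R20, 57S15, 53D45}
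\keywords{Hamiltonian circle actions, Homotopy projective spaces, Characteristic Classes, Splitting invariants, Kervaire classes, Seidel element, Transversality}

\begin{abstract}
Tolman proposed to classify the closed Hamiltonian circle manifolds with the smallest possible Betti numbers. In this paper, we show that a closed symplectic manifold with the integral cohomology ring of $\CP^n$ is PL homeomorphic to $\CP^n$ if it admits a Hamiltonian circle action with isolated fixed points. More generally, this holds whenever the fixed components of dimension at least $8$ are PL homeomorphic to projective spaces. The proof evaluates Sullivan's invariants of the transverse inverse images of linear subspaces. The signatures are controlled by the Chern classes, which we compute for arbitrary fixed sets by means of the Seidel element. The Kervaire invariants are controlled by a vanishing theorem for smooth involutions.
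\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that a Hamiltonian circle action with isolated fixed points determines the homeomorphism type of a symplectic cohomology projective space. Here, a \emph{cohomology $\CP^n$} is a closed smooth manifold $M$ with $H^*(M;\Z)=\Z[x]/(x^{n+1})$, $\deg x=2$. For every $n\geq 3$, there are infinitely many simply connected such manifolds up to homeomorphism. Sullivan classified them up to PL homeomorphism by making a homotopy equivalence $M\to\CP^n$ transverse to the linear subspaces, and recording the signatures and Kervaire invariants of the inverse images. Petrie \cite{Pe} conjectured that a nontrivial smooth circle action forces the Pontrjagin classes, or equivalently these signatures, to be standard. His conjecture says nothing about the Kervaire invariants.

Our main result, Theorem \ref{thm.main}, treats both kinds of invariants for symplectic actions.

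\begin{thm*}
Let $M$ be a symplectic cohomology $\CP^n$ with a nontrivial symplectic circle action. Suppose that every fixed component of real dimension at least $8$ is PL homeomorphic to a complex projective space. Then there is a PL homeomorphism $M\to\CP^n$ that preserves the Chern classes.
\end{thm*}

Since $H^1(M)=0$, such an action is automatically Hamiltonian. The condition on the fixed set is vacuous in the following case.

\begin{cor*}
A symplectic cohomology $\CP^n$ that admits a Hamiltonian circle action with isolated fixed points is PL homeomorphic to $\CP^n$.
\end{cor*}

Section \ref{sec.fixed} compares the weights of the action with those of a linear action, using a Morse-theoretic refinement of Petrie's cyclotomic polynomials. Writing $c_1(M)=\iota x$, we deduce in Section \ref{sec.bound} that $\iota>(n+1)/2$. In this range, the equivariant quantum differential operator of $M$ is hypergeometric. Sections \ref{sec.quantum} and \ref{sec.chern} combine this with the invertibility of the Seidel element to show that the weights are linear and that $c(M)=(1+x)^{n+1}$. This step needs no assumption on the fixed set.

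The Kervaire invariants are the subject of Section \ref{sec.kervaire}, which does not use the symplectic form. There, we pass to the Borel construction of an involution. Its lowest Kervaire class is a binary form, and a desuspension argument along the two fixed components shows that this form has more zeros than its degree allows (Theorem \ref{thm.involution}). The main theorem follows in Section \ref{sec.main} by induction over the fixed sets of the subgroups of order $2^r$.

In dimension $4$, the theorem is contained in Karshon's classification \cite{Ka}, and in dimension $6$ in the work of Tolman \cite{To}, who asked in all dimensions whether the cohomology ring determines the Chern classes. For the ring of $\CP^n$ and isolated fixed points, this is also Conjecture 1 of Li \cite{Li}. The Chern classes of $8$-manifolds with five fixed points were found by Godinho and Sabatini \cite{GS} and Jang and Tolman \cite{JT}. Hattori \cite{Ha} proved Petrie's conjecture for almost complex actions with $\iota\geq n+1$. For minimal fixed sets with two components, Li and Tolman \cite{LT} computed the Chern classes. In that case, Li, Olbermann and Stanley \cite{LOS} obtained simple connectivity, finiteness in each dimension, and uniqueness in low dimensions. Recently, Holmes \cite{Ho} showed that Hamiltonian GKM spaces of pseudoindex $n+1$ are homotopy equivalent to $\CP^n$.

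The computation of minimal sections in Section \ref{sec.quantum} follows McDuff and Tolman \cite{MT}. The operator $G$ of Section \ref{sec.chern} is a version of the shift operators of \cite{BMO,Ir}, which we construct from ordinary quantum cohomology. Spaces of equivariant maps between spheres, as they occur in Section \ref{sec.kervaire}, were studied by Becker and Schultz \cite{BS}.

We do not know whether the assumption on large fixed components can be removed. It is used only to ensure that their own Kervaire invariants vanish. Neither do we determine the diffeomorphism type of $M$.

\textbf{Notation.}
We write $t$ for the standard character of $S^1$, $u=c_1(t)\in H^2(BS^1)$, and $\Phi_m$ for the $m$-th cyclotomic polynomial. For a complex vector bundle $E$, we set $\Lambda(E)=\sum_i(-1)^i\Lambda^iE$. Weights are always counted with multiplicity.

\section{Fixed Point Data}\label{sec.fixed}

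This section collects the consequences of Morse theory that we need. Until the end of Section \ref{sec.chern}, $(M,\omega)$ is a symplectic cohomology $\CP^n$, $n\geq2$, with a nontrivial symplectic circle action. We scale $\omega$ so that $x=[\omega]$ is a generator. Thus $\int_Mx^n=1$.

Let $\phi$ be the moment map with minimum $0$, normalized so that the weight $w$ action on $\C$ has moment map $\pi w|z|^2$. It is a perfect Morse--Bott function whose critical manifolds are the fixed components $F$. Let $F_0$ be the minimum, and let $\nu_F^{\pm}$ be the parts of the normal bundle of $F$ with positive and negative weights. There is an equivariant line bundle $\cL$ with $c_1(\cL)=x$ and weight $-\phi(F)$ over each $F$. In particular, $\phi(F)\in\Z$. Its equivariant Chern class $\tilde x$ satisfies $\tilde x|_F=x-\phi(F)u$.

Set $m_F=\dim_\C F+1$. Let $0=a_0\leq a_1\leq\cdots$ be the list in which every $F$ contributes $m_F$ copies of $\phi(F)$, and let $D=\max\phi$. We define
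\[
E_F^{\pm}=\bigoplus_{\pm(a_j-\phi(F))>0}\cL\, t^{a_j},\qquad
\psi_F^{\pm}(t)=\frac{\prod_d(1-t^{d})}{\prod_w(1-t^{w})},
\]
where $d$ and $w$ run through the absolute values of the weights of $E^\pm_F|_F$ and $\nu_F^\pm$, respectively.

\begin{lemma}\label{lem.psi}
The list of the $a_j$ has $n+1$ entries, distinct fixed components have distinct moment values, and the following hold for every $F$.
\begin{enumerate}
\item $H^*(F;\Z)=\Z[x]/(x^{m_F})$ and $\rk\nu_F^\pm=\rk E_F^\pm$.
\item $\psi_F^\pm$ is a product of polynomials $\Phi_m$ with $2\leq m\leq D$, and $\psi_F^\pm(1)=1$.
\item If $\psi_F^\pm=1$, then $\nu_F^\pm$ and $E_F^\pm|_F$ have the same equivariant Chern character.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in rational equivariant $K$-theory. By the Thom isomorphism, the relative group of the sublevel sets just above and just below a critical level is the sum of the groups $K^*(F)_\Q[t^{\pm1}]$ over the components on that level. Restriction to $F$ is, up to a unit, multiplication by $\Lambda(\nu_F^-)$, which is not a zero divisor. By induction, a class on a sublevel set is therefore determined by its restriction to the fixed points. Moreover, a class that vanishes on all components below $F$ restricts on $F$ to a multiple of $\Lambda(\nu_F^-)$.

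This applies to $\Lambda(E_F^-)$, because $(1-\cL t^{\phi(F')})^{m_{F'}}$ vanishes on $F'$ for dimension reasons. Using $-\phi$ as well, we obtain
\begin{equation}\label{eq.div}
\Lambda(E_F^\pm)|_F=\Lambda(\nu_F^\pm)\cdot\Psi_F^\pm,\qquad \Psi_F^\pm\in K(F)_\Q[t,t^{-1}].
\end{equation}
Restriction to a point shows that $\psi_F^\pm$ is a polynomial. Comparing orders of vanishing at $t=1$ gives $\rk\nu_F^\pm\leq\rk E_F^\pm$. Hence, for every prime $p$,
\[
n+1\leq m_F+\rk E_F^++\rk E_F^-\leq\sum_{F'}m_{F'}\leq\sum_{F'}\dim H^*(F';\F_p)\leq n+1.
\]
The third inequality holds because $F'$ is symplectic. The last is Smith's inequality for a subgroup $\Z/p^r\subset S^1$ with $r$ large. Thus equality holds throughout. This proves the claims on the $a_j$, the moment values and the ranks. It also shows that $H^*(F;\Z)$ is free of rank $m_F$, and that $\psi_F^\pm$ is a product of polynomials $\Phi_m$ with $2\leq m\leq D$.

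Put $a=\phi(F)$. The class $(\tilde x+au)^{m_F-1}\prod_{a_j\neq a}(\tilde x+a_ju)$ vanishes on all other fixed components, so the localization formula \cite{AB} yields
\begin{equation}\label{eq.volume}
\int_Mx^n=\psi_F^+(1)\,\psi_F^-(1)\int_Fx^{m_F-1}.
\end{equation}
The three factors on the right are positive integers, and so equal $1$. This finishes (1) and (2).

As for (3), both $\Lambda(E_F^+)|_F$ and $\Lambda(\nu_F^+)$ are polynomials in $t$ with constant term $1$ and invertible leading coefficient. Hence $\Psi_F^+$ is a polynomial with constant term $1$ and degree $\deg\psi_F^+$. If this degree is $0$, then $\Lambda(E_F^+)|_F=\Lambda(\nu_F^+)$. Comparing coefficients of $t^w$ shows, by induction on $w$, that the weight $w$ parts of the two bundles agree in $K(F)_\Q$. The other sign is treated in the same way.
\end{proof}

\begin{lemma}\label{lem.pi1}
The manifold $M$ is simply connected.
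\end{lemma}

\begin{proof}
All components other than $F_0$ have index at least $2$, so it suffices to treat $F_0$. We may assume $m=m_{F_0}>1$. Let $F_1$ be the next component, and let $\Sigma\cong S^{2m-1}$ be a small sphere in a fiber of $\nu_{F_1}^-$. The sublevel sets below $F_1$ retract equivariantly onto $F_0$, which gives a map $\Sigma/S^1\to F_0$. It pulls $x$ back to $-\phi(F_1)u$ in $H^*(\Sigma/S^1;\Q)=\Q[u]/(u^m)$, and therefore has nonzero degree.

The weighted projective space $\Sigma/S^1$ is simply connected, so the map lifts to the universal cover $\widetilde F_0$. Thus $\widetilde F_0$ is compact, and by Poincar\'e duality its rational cohomology injects into $\Q[u]/(u^m)$. It follows that $|\pi_1(F_0)|\cdot m=\chi(\widetilde F_0)\leq m$.
\end{proof}

Write $c_1(M)=\iota x$ and $\kappa=n+1-\iota$, and let $s>0$ be the sum of the weights at $F_0$. The equivariant first Chern class is $\iota\tilde x+su$, so the weights at $F$ add up to $s-\iota\phi(F)$. Consequently,
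\begin{equation}\label{eq.linear}
\deg\psi_F^+-\deg\psi_F^-=\sum_ja_j-s-\kappa\,\phi(F).
\end{equation}
Applying this to $F_0$ and to the maximum $F_{\max}$, we find
\begin{equation}\label{eq.kappa}
\kappa D=\deg\psi^+_{F_0}+\deg\psi^-_{F_{\max}}\geq0.
\end{equation}
The following is close to Hattori's theorem \cite{Ha}.

\begin{prop}\label{prop.kappazero}
If $\kappa=0$, then $\psi_F^\pm=1$ for all $F$, and $c(M)=(1+x)^{n+1}$.
\end{prop}

\begin{proof}
For $1\leq r\leq n$, let $\Delta_r$ be the degree $2r$ part of the equivariant Chern character of $\sum_j\cL t^{a_j}-1-TM$. It is in a unique way a binary form of degree $r$ in $\tilde x$ and $u$. Call $F$ \emph{linear} if $\psi^+_F=\psi_F^-=1$. In that case $\Delta_r|_F\in\Q x^r$ by Lemma \ref{lem.psi}(3), so $\Delta_r$ is divisible by $(\tilde x+\phi(F)u)^{\min(r,m_F)}$.

By (\ref{eq.kappa}), the two extrema are linear. If $F_0$ is a point, then the next component $F_1$ has a single negative weight. Then $\psi^-_{F_1}(1)=1$ forces $\psi^-_{F_1}=1$, and $F_1$ is linear by (\ref{eq.linear}). In all cases, the numbers $\min(2,m_F)$ of the linear components add up to at least $3$. Hence $\Delta_2=0$.

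Let $e_m\geq0$ be the exponent of $\Phi_m$ in $\psi_F^+\psi_F^-$. Recall that $d^2=\sum_{m\mid d}J_2(m)$, where Jordan's totient $J_2$ is positive. Restricting $\Delta_2$ to a point of $F$ gives $\sum_me_mJ_2(m)=0$, so every $F$ is linear. Since $\sum_F\min(r,m_F)>r$, all $\Delta_r$ vanish.
\end{proof}

\section{A Lower Bound for the First Chern Class}\label{sec.bound}

The equations $\psi_F^\pm(1)=1$ prescribe the products of the positive and of the negative weights. We now convert them into an estimate for the sums.

\begin{prop}\label{prop.bound}
We have $2\kappa<n+1$, that is, $\kappa<\iota$.
\end{prop}

\begin{proof}
Multiply all moment values and weights by $3/D$, so that the $a_j$ become numbers $y_j\in[0,3]$. The right-hand side of (\ref{eq.linear}) becomes an affine function $e(y)$ of slope $-\kappa\leq0$. Put $\gamma(y)=y-1-\log y\geq0$.

Given $\sigma\in[0,1]$, let $F$ be the highest component whose level $y$ satisfies $y\leq\sigma$. Its positive weights $w_1,\dots,w_r$ have the same product as the $r$ numbers $y_j-y$ with $y_j>\sigma$. Let $\mu$ be the geometric mean of the corresponding numbers $y_j-\sigma$. The arithmetic-geometric mean inequality and the superadditivity of the geometric mean give
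\[
\frac1r\sum_iw_i\;\geq\;\mu+(\sigma-y)\;\geq\;1+\log\mu+(\sigma-y).
\]
Since $\deg\psi_F^-\geq0$, we obtain
\[
e(\sigma)\leq e(y)\leq\sum_{y_j>\sigma}(y_j-y)-\sum_iw_i\leq\sum_{y_j>\sigma}\gamma(y_j-\sigma).
\]
Symmetrically, $-e(3-\sigma)\leq\sum_{3-y_j>\sigma}\gamma(3-y_j-\sigma)$. We add these inequalities and integrate over $\sigma\in[0,1]$. As $e(\sigma)-e(3-\sigma)=\kappa(3-2\sigma)$, the result is
\[
2\kappa\leq\sum_{j=0}^n\bigl(\Gamma(y_j)+\Gamma(3-y_j)\bigr),\qquad\Gamma(y)=\int_{\max(0,y-1)}^y\gamma .
\]

It remains to check that $\Gamma(y)+\Gamma(3-y)<1$ for $0\leq y\leq\frac32$. The function $\Gamma$ is increasing on $[0,1]$ and convex on $[1,3]$. The primitive $y^2/2-y\log y$ of $\gamma$ yields
\begin{gather*}
\Gamma(\tfrac14)=\tfrac1{32}+\tfrac12\log2<0.4,\qquad\Gamma(1)=0.5,\\
\Gamma(2)=\tfrac32-2\log2<0.12,\qquad\Gamma(3)=\tfrac52-3\log3+2\log2<0.6.
\end{gather*}
Hence $\Gamma<0.6$ everywhere, which settles the case $y\leq\frac14$. By convexity $\Gamma(\frac{11}4)<0.48$, so $\Gamma<0.5$ on $(1,\frac{11}4]$. This settles the case $\frac14\leq y\leq\frac32$.
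\end{proof}

\section{Quantum Cohomology of the Borel Construction}\label{sec.quantum}

By Proposition \ref{prop.bound}, $M$ is monotone. In this section, we compute some Gromov--Witten invariants of a monotone approximation to its Borel construction. Here and in Section \ref{sec.chern}, cohomology has complex coefficients, and $H^{2i}$ is given degree $i$.

\subsection{Recollections}
We use the genus zero theory of closed monotone symplectic manifolds as developed in \cite[Chapters 7, 8 and 11]{MS}. The small quantum product $\star$ is graded, commutative and associative, and the divisor axiom holds. An invariant vanishes if, for some tame $J$, no stable map satisfies its constraints. If all stable maps that satisfy them are simple regular spheres, transverse to the constraints, then the invariant is their signed number. In addition, we need the following two results.

\begin{thm}[see Section 7.2 in \cite{MS}]\label{thm.obstruction}
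Suppose that the class $A$ is not a sum of two or more classes of nonconstant $J$-spheres, and that the $J$-spheres in class $A$ form a manifold whose tangent spaces are the kernels of the linearized operators. Then the invariants in class $A$ are obtained by integrating over the moduli space of marked stable maps against the Euler class of the bundle of cokernels.
\end{thm}

\begin{thm}[\cite{Se}, \cite{LMP}; see Section 11.4 in \cite{MS}]\label{thm.seidel}
Consider a Hamiltonian fibration over $S^2$ with closed monotone fiber $M$. Its Seidel element, which counts holomorphic sections through cycles in one fiber, is invertible in the quantum cohomology of $M$ over the Novikov field.
\end{thm}

\subsection{The Borel Construction}
Choose $N$ so large that $\rho:=N+1-s>s+n+1$. Let
\[
\pi\colon Y=S^{2N+1}\times_{S^1}M\longrightarrow\CP^N
\]
be the associated bundle, formed so that the character $t^w$ induces $\cO(-w)$. Let $j\colon M\to Y$ be the inclusion of a fiber, $h$ the hyperplane class, and $\xi$ the class induced by $\tilde x$. Then $\xi|_{F\times\CP^N}=x+\phi(F)h$. The monomials $h^l\xi^r$ with $l\leq N$, $r\leq n$ form a basis of $H^*(Y)$. Since the equivariant cohomology of $M$ injects into that of the fixed set,
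\begin{equation}\label{eq.Pi}
\Pi(\xi,h)=0,\qquad\text{where }\Pi(\theta,\lambda)=\prod_{i=0}^n(\theta-a_i\lambda).
\end{equation}

The standard connection splits $TY$ into vertical and horizontal parts. The class $\xi$ is represented by the coupling form $\tau=\omega_{\mathrm{vert}}+\phi\,\pi^*\omega_{\mathrm{FS}}$. We have $c_1(Y)=\iota\xi+\rho h$, so $\tau+(\rho/\iota)\pi^*\omega_{\mathrm{FS}}$ is a monotone symplectic form. Let $J$ be the sum of an invariant compatible almost complex structure on $M$ and the horizontal lift of the complex structure on $\CP^N$. Then $J$ is compatible with this form, $\pi$ is holomorphic, and $\tau$ is semipositive.

Hence the quantum product of $Y$ is defined on $V=H^*(Y)[q,Q]$, where a class $A$ is recorded by $q^{\xi\cdot A}Q^{h\cdot A}$, and $\deg q=\iota$, $\deg Q=\rho$. By the divisor axiom,
\[
h\star\alpha\equiv h\alpha+Q\,T(\alpha)\pmod{Q^2},
\]
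where the $\C[q]$-linear operator $T$ is given by the two-point invariants in the classes with $h\cdot A=1$. We set
\[
v=\sum_{r=0}^N(h+1)^{N-r}\,T(h^r),\qquad g(\lambda)=\prod_w\prod_{l=0}^{w-1}(w\lambda+l),
\]
where $w$ runs through the nonzero weights at $F_0$. Note that $T(h^r)$ is homogeneous of degree $s-(N-r)$.

\begin{lemma}\label{lem.gw}
The following hold.
\begin{enumerate}
\item The map $j^*\colon V/(Q)\to QH(M)=H^*(M)[q]$ preserves quantum products.
\item The class $j^*T(h^N)$ is, up to a power of $q$, the Seidel element of the restriction of $Y$ to a line.
\item For $\pt\in F_0$, the restriction of $v|_{q=0}$ to $\pt\times\CP^N$ is $\pm g(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), perturb $J$ slightly, keeping $\pi$ holomorphic, so that it is generic on the fiber, respectively over the line.

A stable map with $h\cdot A=0$ that meets $j(M)$ lies in $j(M)$. Its linearized operator in the normal directions is the standard one on $\cO^{N}$. This operator is surjective, and evaluation at one point is an isomorphism on its kernel. Thus $\langle\alpha,\alpha',j_*\beta\rangle^Y_A=\langle j^*\alpha,j^*\alpha',\beta\rangle_A^M$, which is (1).

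Similarly, a stable map with $h\cdot A=1$ that meets two given fibers lies over the line through their base points. The normal operator is now the standard one on $\cO(1)^{N-1}$. It is surjective, and evaluation at two points is an isomorphism on its kernel. Since $h^N$ is dual to a fiber, $\langle h^N,j_*\beta\rangle^Y_A$ counts the sections over this line that pass through a cycle dual to $\beta$. This is (2).

For (3), we use the unperturbed $J$. A curve with $\xi\cdot A=0$ and $h\cdot A=1$ is horizontal and lies in $\{\phi=0\}$. It is therefore a line in some $\pt\times\CP^N$, $\pt\in F_0$, and $A$ is indecomposable. Along such a line, the linearized operator is the standard one on
$T\CP^N\oplus T_{\pt}F_0\oplus\bigoplus_w\cO(-w)$ (compare \cite{MT}). Hence Theorem \ref{thm.obstruction} applies, with cokernels $\bigoplus_wH^1(\cO(-w))$.

Fix $\pt$, and let $\mathcal S$ be the tautological rank two bundle on the Grassmannian of lines. On the manifold of lines with one marked point, $\mathcal S^*$ has Chern roots $h$ and $\mu$. Since $H^1(\cO(-w))=\operatorname{Sym}^{w-2}\mathcal S\otimes\det\mathcal S$, the Euler class of the cokernels is
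\[
e(h,\mu)=\pm\prod_w\prod_{l=1}^{w-1}\bigl(l\mu+(w-l)h\bigr).
\]
Integrating the $r$-th power of the hyperplane class over the other marked point gives $(\mu^r-h^r)/(\mu-h)$. Integration over the lines through a point sends a polynomial $f(h,\mu)$ to the coefficient $[\mu^N]\,(\mu-h)f$. Finally, pushing forward from $F_0\times\CP^N$ to $Y$ and restricting to $\pt\times\CP^N$ multiplies by $\prod_w(-wh)$. As $\deg e<N$, the class $T(h^r)|_{q=0}$ therefore restricts to
\[
\prod_w(-wh)\cdot[\mu^N]\,(\mu^r-h^r)\,e(h,\mu)=\prod_w(-wh)\cdot[\mu^{N-r}]\,e(h,\mu).
\]
So $v|_{q=0}$ restricts to $\prod_w(-wh)\cdot e(h,h+1)=\pm g(h)$.
\end{proof}

\section{The Chern Classes}\label{sec.chern}

We now show that $\kappa=0$. The link between quantum cohomology and the weights is the following identity.

\begin{prop}\label{prop.identity}
Suppose that $\kappa>0$. Then $k=s/\iota$ is a positive integer, and there are nonzero complex polynomials $p$ and $C$ with $\deg p\leq\kappa$ such that
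\begin{equation}\label{eq.identity}
g(\lambda)\prod_{l=1}^kp(-k\lambda-l)=C(\lambda)\prod_{j=0}^n\prod_{l=0}^{a_j-1}(a_j\lambda+l).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Two differential operators.}
The operators $\hat\xi=\xi\star{}+q\partial_q$ and $\hat h=h\star{}+Q\partial_Q$ on $V$ commute, by associativity and the divisor axiom. Let $\cD$ be the algebra generated by $\theta$, $q$ and a central element $\lambda$, subject to $\theta q=q(\theta+1)$. It is filtered by $\deg\theta=\deg\lambda=1$, $\deg q=\iota$, and it acts on $V$ through $\theta\mapsto\hat\xi$, $\lambda\mapsto\hat h$.

In degrees below $\rho$, the variable $Q$ cannot occur, and $q^i\lambda^l\theta^r\cdot1\equiv q^ih^l\xi^r$ modulo $q^{i+1}$. Hence, for $e<\rho$, the map $U\mapsto U\cdot1$ is a bijection from the operators of degree at most $e$ and order at most $n$ in $\theta$ onto the elements of $V$ of degree at most $e$. By (\ref{eq.Pi}) and $\kappa<\iota$, there is thus a polynomial $P(\theta,\lambda)$ of degree at most $\kappa$ such that
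\[
\cH_\lambda:=\Pi(\theta,\lambda)-qP(\theta,\lambda)
\]
annihilates $1$. This operator is monic of order $n+1$ in $\theta$. Division with remainder shows that every operator of degree below $\rho$ that annihilates $1$ lies in $\cD\cH_\lambda$.

Since $\hat hQ=Q(\hat h+1)$ and $N+1<2\rho$, we have $\hat h^{N+1}\cdot1=Qv$. Write $v=G\cdot1$, where
\[
G=\sum_iq^iG_i(\theta,\lambda),\qquad\deg G_i\leq s-i\iota.
\]
Then $0=\cH_\lambda\hat h^{N+1}\cdot1=Q\,\cH_{\lambda+1}G\cdot1$. As $s+n+1<\rho$, we conclude that
\begin{equation}\label{eq.intertwine}
\cH_{\lambda+1}\,G=G'\,\cH_\lambda\qquad\text{for some }G'\in\cD.
\end{equation}
Moreover, $G_0(0,\lambda)=\pm g(\lambda)$ by Lemma \ref{lem.gw}(3), because $\xi$ vanishes on $\pt\times\CP^N$ and $s\leq N$.

\emph{Step 2. The highest term of $G$.}
The degree $s$ part of $v$ restricts on $M$ to $j^*T(h^N)$. By Lemma \ref{lem.gw}(1), this class is also obtained by substituting $\theta=x$, $\lambda=0$ into the degree $s$ part of $G$ and computing in $QH(M)$. For degree reasons,
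\[
QH(M)=\C[x,q]/(x^{n+1}-cqx^\kappa)
\]
for some constant $c$. Since $\kappa>0$, the assignment $x\mapsto0$ defines a homomorphism $QH(M)\to\C[q]$. By Lemma \ref{lem.gw}(2) and Theorem \ref{thm.seidel}, it does not annihilate $j^*T(h^N)$. Therefore $k=s/\iota$ is an integer, and $G_k$ is a nonzero constant.

\emph{Step 3. The form of $P$.}
Let $\cD$ act on $\C(\lambda)[[q]]$ by $\theta=q\partial_q$. We have $\Pi(0,\lambda)=0$ and $\Pi(d,\lambda)\neq0$ for $d\geq1$. So the kernel of $\cH_\lambda$ is spanned by one series $f_\lambda=\sum_dc_d(\lambda)q^d$ with $c_0=1$, and (\ref{eq.intertwine}) gives
\begin{equation}\label{eq.shift}
Gf_\lambda=\pm g(\lambda)f_{\lambda+1}.
\end{equation}
If $P$ were zero, then $f_\lambda=1$, and (\ref{eq.shift}) would contradict $G_k\neq0$. Thus $P\neq0$.

Comparing the highest powers of $q$ in (\ref{eq.intertwine}), we see that $P(\theta,\lambda)$ divides $P(\theta+k,\lambda+1)$. These polynomials have the same leading form, so they are equal. Hence $P=p(\theta-k\lambda)$ for a nonzero polynomial $p$ of degree at most $\kappa$, and
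\[
c_d(\lambda)=\prod_{l=0}^{d-1}p(l-k\lambda)\Big/\prod_{l=1}^d\Pi(l,\lambda).
\]

\emph{Step 4. The identity.}
Put
\[
A(d,\lambda)=\prod_{j}\prod_{l=0}^{a_j-1}(d-l-a_j\lambda),\qquad B(d,\lambda)=\prod_{l=1}^kp(d-l-k\lambda).
\]
Telescoping gives
\[
\frac{c_d(\lambda+1)}{c_d(\lambda)}=\frac{A(d,\lambda)\,B(0,\lambda)}{A(0,\lambda)\,B(d,\lambda)}.
\]
For $d\geq k$, multiply the coefficient of $q^d$ in (\ref{eq.shift}) by $B(d,\lambda)/c_d(\lambda)$. We obtain
\begin{multline*}
\pm\frac{g(\lambda)B(0,\lambda)}{A(0,\lambda)}\,A(d,\lambda)\\
=\sum_{i=0}^kG_i(d-i,\lambda)\prod_{l=1}^i\Pi(d-l+1,\lambda)\prod_{l=i+1}^kp(d-l-k\lambda).
\end{multline*}
This holds for infinitely many $d$, hence identically in $d$. The right-hand side lies in $\C[d,\lambda]$, and $A$ is monic in $d$. So $g(\lambda)B(0,\lambda)/A(0,\lambda)$ is a polynomial, which is (\ref{eq.identity}).
\end{proof}

\begin{thm}\label{thm.chern}
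We have $c(M)=(1+x)^{n+1}$, and the nonzero weights at every fixed component $F$ are the nonzero numbers $a_j-\phi(F)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop.kappazero}, it suffices to exclude $\kappa>0$. In that case, taking degrees in (\ref{eq.identity}) gives
\[
0\leq\deg C=k(\iota+\deg p)-\sum_ja_j\leq k(n+1)-\sum_ja_j.
\]
Reversing the action replaces the $a_j$ by the $D-a_j$, and $s$ by $\iota D-s$. It therefore replaces $k$ by $D-k$, and changes the sign of the right-hand side. Thus, for both actions, $C$ is constant and $\deg p=\kappa$. We choose the action for which $k\geq D/2$.

Apply the map $\lambda\mapsto e^{2\pi i\lambda}$ to the zeros of the two sides of (\ref{eq.identity}), counted with multiplicity. This yields
\[
\psi^+_{F_0}(t)=\prod_{p(\alpha)=0}\bigl(t^k-e^{-2\pi i\alpha}\bigr).
\]
By Lemma \ref{lem.psi}(2), each $e^{-2\pi i\alpha}$ is a root of unity of some order $m\geq2$. One of its $k$-th roots has order $km$, so the same lemma gives $km\leq D$. Hence $m=2$ for every $\alpha$, and $\psi_{F_0}^+(1)=2^\kappa$. This contradicts $\psi_{F_0}^+(1)=1$.
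\end{proof}

\section{Kervaire Classes and Involutions}\label{sec.kervaire}

This section concerns smooth manifolds only. After recalling the necessary surgery theory, we study the Kervaire classes of odd maps between sphere bundles, and apply the result to involutions.

\subsection{Normal Invariants}
A fiber homotopy equivalence between the sphere bundles of two vector bundles over $X$ defines an element of $[X,G/O]$, which is a group under Whitney sum. If $X$ is a closed manifold, then the associated degree one normal map is obtained by extending radially and taking the transverse inverse image of a section.

\begin{thm}[Sullivan; see \cite{RS} and Chapter 4 in \cite{MM}]\label{thm.kervaire}
There is a class $\cK=\cK_2+\cK_6+\cK_{10}+\cdots$ in $H^*(G/O;\F_2)$, pulled back from $G/PL$, such that $\cK(\eta+\eta')=\cK(\eta)+\cK(\eta')$. For a closed even-dimensional manifold $Z$ with total Wu class $V_Z$, the Kervaire obstruction of the normal map given by $\eta\in[Z,G/O]$ is $\langle V_Z^2\,\cK(\eta),[Z]\rangle$.
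\end{thm}

The Kervaire obstruction is the Arf invariant of a form on the middle-dimensional kernel. So it vanishes for maps that induce an isomorphism on mod $2$ homology.

Let $X$ be a cohomology $\CP^m$ with generator $x$, and let $f\colon X\to\CP^m$ classify $x$. Being a homology equivalence, $f$ induces isomorphisms on $KO^*$ and on $[-,G/O]$. Hence it can be covered by bundle data, and the resulting normal invariant $\eta(X)\in[\CP^m,G/O]$ does not depend on them. We write $\cK(X)=\cK(\eta(X))$. The surgery obstruction of the restriction of $\eta(X)$ to $\CP^i$ is the \emph{splitting invariant} $s_{2i}(X)$.

\begin{thm}[Sullivan; see Section 14C in \cite{Wa}]\label{thm.sullivan}
For $m\geq2$, an element of $[\CP^m,G/PL]$ is determined by its splitting invariants $s_4,s_6,\dots,s_{2m}$. If $m\geq3$, $X$ is simply connected, and $s_{2i}(X)=0$ for $2\leq i\leq m-1$, then $f$ is homotopic to a PL homeomorphism.
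\end{thm}

\subsection{Odd Maps of Sphere Bundles}
Let $E,E'$ be real vector bundles of rank $r$ over a finite complex $X$. Let $\beta\colon S(E)\to S(E')$ be a fiber homotopy equivalence that is \emph{odd}, that is, $\beta(-e)=-\beta(e)$. Let $\ell$ be the tautological line bundle over $\RP^\infty$, and let $z=w_1(\ell)$. Then $\beta$ induces a fiber homotopy equivalence $S(E\otimes\ell)\to S(E'\otimes\ell)$, and hence a class
\[
[\beta]\in[X\times\RP^\infty,G/O].
\]
This class does not change when $\beta$ is suspended.

\begin{lemma}\label{lem.odd}
Suppose that $\cK([\beta])$ vanishes in degrees below the even number $d$. Write its degree $d$ part as $\sum_{a+b=d}c_az^b$ with $c_a\in H^a(X;\F_2)$. Then $c_a=0$ whenever $b\geq r-1$ or $b>a$.
\end{lemma}

\begin{proof}
Let $\mathcal M_t$ be the space of odd self-maps of $S^{t-1}$. We first check that suspension $\mathcal M_t\to\mathcal M_{t+1}$ is $(t-2)$-connected. The subspace $\mathcal M'\subset\mathcal M_{t+1}$ of maps that fix the poles is the fiber of an evaluation map to $S^t$. So its inclusion is $(t-1)$-connected. Furthermore, $\mathcal M'$ is the space of equivariant maps from $S^{t-1}$ to the space $\Omega$ of paths between the poles, where the involution reverses a path and applies the antipode. The map $S^{t-1}\to\Omega$ given by the meridians is equivariant, and it is $(2t-3)$-connected by Freudenthal's theorem. Since $S^{t-1}$ is a free complex of dimension $t-1$, the induced map $\mathcal M_t\to\mathcal M'$ is $(t-2)$-connected.

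We now argue by induction on $a$, noting that the condition on $(a,b)$ persists when $a$ decreases. By Thom's realization theorem, it suffices to evaluate $c_a$ on a closed $a$-manifold $A$ mapping to $X$. Over $A$, we may arrange that $r=b+1$ without changing $[\beta]$. If $r\leq b+1$, this is done by suspending. Otherwise $r>b+1\geq a+2$. Then $E$ and $E'$ split off trivial summands of rank $r-b-1$, and the connectivity just proved allows us to desuspend $\beta$. We may also take $\beta$ to be smooth.

Let $Z=S(E')/\pm1$. This is a closed $d$-manifold, and its tautological line bundle defines a map $Z\to A\times\RP^\infty$. Over $Z$, the bundle $E'\otimes\ell$ has a tautological unit section. The radial extension of $\beta$ is transverse to this section, since $(e',e)\mapsto\beta(e)-e'$ is a fiberwise submersion $S(E')\times E\to E'$ along its zero set. The inverse image of the section is $S(E)/\pm1$. Hence the normal map of $[\beta]|_Z$ is the map
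\[
S(E)/\pm1\longrightarrow S(E')/\pm1
\]
induced by $\beta$. By the Leray--Hirsch theorem, it is a mod $2$ homology isomorphism. Theorem \ref{thm.kervaire} and the induction hypothesis now give
\[
0=\sum_{a'\leq a}\langle c_{a'}z^{d-a'},[Z]\rangle=\langle c_a,[A]\rangle.\qedhere
\]
\end{proof}

\subsection{Involutions}
We proceed to the vanishing theorem.

\begin{thm}\label{thm.involution}
Let $M$ be a simply connected cohomology $\CP^n$ with a smooth involution that lifts to a complex line bundle $\cL$ with $c_1(\cL)=x$. Suppose that the fixed set is $X_0\sqcup X_1$, that the involution acts on $\cL|_{X_\epsilon}$ by $(-1)^\epsilon$, and that
\[
H^*(X_\epsilon;\Z)=\Z[x]/(x^{n_\epsilon}),\qquad n_0,n_1\geq1,\qquad n_0+n_1=n+1.
\]
If $\cK(X_0)=0$ and $\cK(X_1)=0$, then $\cK(M)=0$.
\end{thm}

\begin{proof}
Let $\mathbb P=\CP^n$ carry the linear involution with fixed components $\mathbb P_\epsilon=\CP^{n_\epsilon-1}$. We begin by constructing an equivariant homotopy equivalence $f\colon M\to\mathbb P$.

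Let $U_\epsilon$ be disjoint closed invariant tubular neighborhoods of the $X_\epsilon$, and let $W$ be the closure of their complement. We identify $\cL|_{U_\epsilon}$ equivariantly with the pullback of $\cL|_{X_\epsilon}$. The Gysin map of $X_1\subset M$ sends $x^l$ to $\pm x^{l+n_0}$. Hence $H^*(M-X_1;\Z)=\Z[x]/(x^{n_0})$ restricts isomorphically to $X_0$, and the pair $(W,\partial U_0)$ is acyclic. Its quotient by the free involution is then acyclic as well.

For dimension reasons, $\cL^{\oplus n_0}$ has a unit section over $X_0$, and hence an invariant one over $U_0$. The obstructions to extending it invariantly over $W$ lie in the cohomology of the quotient pair, with constant coefficients, and so they vanish. We extend the resulting section radially over $U_1$. This gives an invariant section $\sigma_0$ of $\cL^{\oplus n_0}$ with zero set $X_1$. Likewise, we obtain an anti-invariant section $\sigma_1$ of $\cL^{\oplus n_1}$ with zero set $X_0$.

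The equivariant map $f=[\sigma_0:\sigma_1]$ classifies $x$, so it is a homotopy equivalence. It satisfies $f^{-1}(\mathbb P_0)=X_0$, and its restriction $f_0\colon X_0\to\mathbb P_0$ classifies $x$ as well. On $U_0$, it is a fiber preserving map over $f_0$ into the normal bundle $\mathbb P-\mathbb P_1$ of $\mathbb P_0$. Indeed, it is the cone on the odd map
\[
\beta=\sigma_1|\colon\partial U_0\longrightarrow S(\cL^{\oplus n_1}|_{X_0}).
\]
Since $f$ and $f_0$ have degree $\pm1$, the map $\beta$ has degree $\pm1$ on each fiber. So it is a fiber homotopy equivalence between sphere bundles of real rank $2n_1$.

Fix $R>2n$. Let $\eta$ be the normal invariant of the homotopy equivalence
\[
M\times_{\Z/2}S^R\longrightarrow\mathbb P\times_{\Z/2}S^R
\]
induced by $f$. It restricts to $\eta(M)$ on a fiber over $\RP^R$. Its restriction to $\mathbb P_0\times\RP^R$ is represented by the transverse inverse image of this submanifold. By the form of $f$ on $U_0$, that normal map is the composite of the normal map of $[\beta]$ with the homology equivalence $f_0\times\mathrm{id}$. Its normal invariant is therefore $\eta(X_0)+\eta'$, where $(f_0\times\mathrm{id})^*\eta'=[\beta]$. As $\cK$ is additive and $\cK(X_0)=0$, we conclude that
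\begin{equation}\label{eq.restrict}
(f_0\times\mathrm{id})^*\cK(\eta)=\cK([\beta])\quad\text{in }H^*(X_0\times\RP^R;\F_2).
\end{equation}

We claim that $\cK(\eta)$ vanishes in degrees at most $2n$. Suppose not, and let $\cK_{2i}(\eta)$ be its lowest nonzero component. Then $i$ is odd and $i\leq n$. Let $y$ be the mod $2$ Chern class of the line bundle on $\mathbb P\times_{\Z/2}S^R$ induced by $\cO(1)$. It restricts to $x$ on $\mathbb P_0\times\RP^R$, and to $x+z^2$ on $\mathbb P_1\times\RP^R$. By the Leray--Hirsch theorem, $\cK_{2i}(\eta)$ is in a unique way a binary form of degree $i$ in $y$ and $z^2$.

By (\ref{eq.restrict}) and Lemma \ref{lem.odd}, the coefficient of $y^lz^{2(i-l)}$ vanishes whenever $l<n_0$ and either $i-l\geq n_1$ or $i-l>l$. The same argument applies at $X_1$, with $y+z^2$ in place of $y$. Hence the form is divisible by $y^{e_0}(y+z^2)^{e_1}$, where
\[
e_\epsilon=\min\Bigl\{n_\epsilon,\ \max\bigl\{i+1-n_{1-\epsilon},\ \tfrac{i+1}2\bigr\}\Bigr\}.
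\]
If $n_0,n_1\geq(i+1)/2$, then $e_0=e_1=(i+1)/2$. If, say, $n_1<(i+1)/2$, then $e_1=n_1$, and $e_0=i+1-n_1$ because $n_0+n_1\geq i+1$. In both cases $e_0+e_1=i+1$. A form of degree $i$ with such a factor is zero, which is a contradiction.

This proves the claim, and restriction to a fiber gives $\cK(M)=0$.
\end{proof}

\section{The Homeomorphism Type}\label{sec.main}

We return to symplectic actions, and first verify the assumptions of Theorem \ref{thm.involution}.

\begin{lemma}\label{lem.fixedinv}
In the setting of Section \ref{sec.fixed}, suppose that the action is effective. Let $n_\epsilon$ be the number of $j$ with $a_j\equiv\epsilon\pmod2$. Then $n_0,n_1\geq1$, and the fixed set of $-1\in S^1$ consists of two invariant symplectic submanifolds $X_0,X_1$ with $H^*(X_\epsilon;\Z)=\Z[x]/(x^{n_\epsilon})$. The element $-1$ acts on $\cL|_{X_\epsilon}$ by $(-1)^\epsilon$.
\end{lemma}

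\begin{proof}
Some weight at $F_0$ is odd, so both parities occur by Theorem \ref{thm.chern}. Let $X$ be a component of the fixed set of $-1$, and let $(-1)^\epsilon$ be the sign of the action on $\cL|_X$. Then $X$ is a closed Hamiltonian circle manifold, and all its fixed components $F$ satisfy $\phi(F)\equiv\epsilon\pmod 2$. By Theorem \ref{thm.chern}, $\dim_\C X=n_\epsilon-1$.

Morse--Bott theory and Lemma \ref{lem.psi}(1) show that $H^*(X;\Z)$ is free of rank $\sum_{F\subset X}m_F\leq n_\epsilon$. Since $X$ is symplectic, this rank is at least $n_\epsilon$. Thus $X$ contains every $F$ of parity $\epsilon$. The computation (\ref{eq.volume}), carried out on $X$ with the weights of Theorem \ref{thm.chern}, gives $\int_Xx^{n_\epsilon-1}=1$. Hence the powers of $x$ form a basis of $H^*(X;\Z)$.
\end{proof}

\begin{thm}\label{thm.main}
Let $M$ be a symplectic cohomology $\CP^n$ with a nontrivial symplectic circle action. Suppose that every fixed component of real dimension at least $8$ is PL homeomorphic to a complex projective space. Then there is a PL homeomorphism $M\to\CP^n$ that preserves the Chern classes.
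\end{thm}

\begin{proof}
The case $n=1$ is clear, and the case $n=2$ follows from Karshon's classification \cite{Ka}. Let $n\geq3$. By Lemma \ref{lem.pi1}, the map $f\colon M\to\CP^n$ classifying $x$ is a homotopy equivalence. By Theorem \ref{thm.chern}, it preserves the Chern classes, and hence the $L$-class. The transverse inverse image of $\CP^{2l}$ therefore has signature
\[
\langle L(M)\tanh(x)^{n-2l},[M]\rangle=1.
\]
So $s_{4l}(M)=0$ for all $l$.

Next, we show that $\cK(F)=0$ for every fixed component $F$. If $F$ is PL homeomorphic to a projective space, then the homeomorphism can be chosen to classify $x$, by composing it with complex conjugation if necessary. So $\eta(F)$ is trivial in $G/PL$. This covers all dimensions except $4$ and $6$. In these dimensions, Theorem \ref{thm.chern} and Lemma \ref{lem.psi}(3) give $c(F)=(1+x)^{m_F}$, whence $s_4(F)=0$ as above. If $\dim F=6$, then $s_6(F)=0$ because $F\to\CP^3$ is a homology equivalence. By Theorem \ref{thm.sullivan}, $\eta(F)$ is again trivial in $G/PL$.

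We now prove $\cK(M)=0$ by induction on the dimension, for all symplectic cohomology projective spaces with a nontrivial symplectic circle action whose fixed components satisfy $\cK(F)=0$. For $S^2$ there is nothing to prove. In general, we divide by the kernel of the action and apply Lemma \ref{lem.fixedinv}. Each $X_\epsilon$ is either a fixed component, or a manifold of lower dimension to which the induction hypothesis applies. Thus $\cK(X_0)=\cK(X_1)=0$. Lemma \ref{lem.pi1} and Theorem \ref{thm.involution} then yield $\cK(M)=0$.

By Theorem \ref{thm.kervaire}, it follows that $s_{4l+2}(M)=0$ for all $l$. So all splitting invariants vanish, and Theorem \ref{thm.sullivan} shows that $f$ is homotopic to a PL homeomorphism.
\end{proof}

\end{document}
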